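\documentclass[11pt]{amsart}
\usepackage[text={450pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\FE}{FE}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Roughness of the random-phase sine-Gordon model]{Roughness of the random-phase sine-Gordon model in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A prediction going back to Larkin (1970) and to Imry and Ma (1975) is that an arbitrarily weak random potential makes an elastic medium rough in dimensions $d\le4$. For charge-density waves and vortex lattices, the potential is periodic in the displacement. The basic example is the random-phase sine-Gordon model.

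We prove the prediction for this model, at every temperature including zero and at every disorder strength. More generally, we show that a harmonic surface in dimension $d\le4$ delocalizes whenever the potentials at different sites are independent copies of a non-constant, continuous, stationary process with square-integrable supremum. No mixing in the height direction is assumed. For periodic potentials we also bound the mean square height in a box of side $L$ from below, by $c\ln\ln L$ in three dimensions and by a multiple of the iterated logarithm of $L$ in four.
\end{abstract}

\maketitle

\section{Introduction}

An elastic medium in a frozen random potential deforms to profit from the wells of the potential. A deformation of unit amplitude on scale $R$ costs an elastic energy of order $R^{d-2}$, and one expects it to change the potential energy by a random amount of order $R^{d/2}$. This suggests that the displacements are unbounded in dimensions $d\le4$, however weak the disorder~\cite{L70,IM75}. The standard model for periodic media, such as charge-density waves~\cite{FL78,LR79} and, in a scalar approximation, vortex lattices~\cite{GL95}, has the formal Hamiltonian
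\begin{equation}\label{eq:RPSG}
\frac12\sum_{x\sim y}(u_x-u_y)^2-\lambda\sum_x\cos\big(2\pi(u_x-a_x)\big),\qquad u:\Z^d\to\R,
\end{equation}
with independent uniform phases $a_x\in[0,1)$. It is called the random-phase sine-Gordon model, or the random-field $XY$ model without vortices. Its three-dimensional phase is known as the Bragg glass.

To our knowledge, the literature contains no proof that~\eqref{eq:RPSG} is rough in dimension three or four, at any temperature. The known delocalization theorems in these dimensions concern linear potentials~\cite{DHP2}, or potentials that decorrelate in the height direction~\cite{DEHP}. In both cases a small change of the disorder can push the surface one way over a long range of heights. A periodic potential cannot do so, as its force averages to zero over each period. For the random-field $XY$ model, Aizenman and Wehr~\cite{AW90} proved that the magnetization vanishes when $d\le4$, and Dario, Harel and Peled~\cite{DHP} gave rates. The analogous statement for~\eqref{eq:RPSG} is that the average of $e^{2\pi iu_x}$ tends to zero. This does not imply roughness, since it also holds for heights spread uniformly over $[0,1]$.

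We prove that (1) the surface delocalizes in every dimension $d\le4$, for a general class of stationary potentials containing~\eqref{eq:RPSG}, and (2) for periodic potentials, its mean square height diverges at an explicit rate. The rates are slower than the predicted ones, which remain open for~\eqref{eq:RPSG}.

The proofs are built on the method of~\cite{DHP}. There, one rotates the disorder together with the spins along a spin wave, which controls the free energy as a function of the disorder at a cost $R^{d-2}$. Convexity then converts bounds on free energies into bounds on their derivatives, and the argument is repeated over many scales. We combine the convexity step with the lattice structure of real heights. It then controls the whole configuration, and not only a spatial average. This lets us show that a localized surface would be a local function of the disorder, and the spin wave rules such a function out.

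Section~\ref{sec:setup} states the results, Section~\ref{sec:background} reviews earlier work and Section~\ref{sec:strategy} outlines the arguments. Section~\ref{sec:prelim} collects common tools. The two theorems are proved in Sections~\ref{sec:general} and~\ref{sec:periodic}, and Section~\ref{sec:discussion} lists open problems.

\section{Surfaces in a stationary random potential}\label{sec:setup}

\subsection{The setup}
Let $V:\R\to\R$ be a random continuous function, and write $\|V\|:=\sup_t|V(t)|$. We assume throughout:
\begin{enumerate}
\item \emph{Stationarity:} $V(\cdot+s)$ has the law of $V$ for each $s\in\R$.
\item \emph{Integrability:} $\E\|V\|^2<\infty$.
\item \emph{Non-degeneracy:} with positive probability, $V$ is not a constant function.
\end{enumerate}
The disorder $\eta=(\eta_x)_{x\in\Z^d}$ consists of independent copies of $V$. Its law and expectation are denoted by $\P$ and $\E$.

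Let $\Lambda\subset\Z^d$ be a box, and let $\partial\Lambda$ be the set of vertices outside $\Lambda$ with a neighbor in $\Lambda$. Given $\tau\in\R^{\partial\Lambda}$, we extend $u\in\R^\Lambda$ by $\tau$ and set
\[
H^\tau_\Lambda(u):=\frac12\sum_{\substack{x\sim y\\ \{x,y\}\cap\Lambda\ne\emptyset}}(u_x-u_y)^2+\sum_{x\in\Lambda}\eta_x(u_x),
\]
each edge being counted once. For $\beta\in(0,\infty)$, the thermal expectation $\langle\cdot\rangle^\tau_\Lambda$ refers to the probability measure proportional to $e^{-\beta H_\Lambda^\tau(u)}du$. For $\beta=\infty$ it is evaluation at any minimizer.

We work in $\Lambda_L:=\{-L,\dots,L\}^d$ and allow all boundary conditions in
\[
\T_L:=\Big\{\tau\in\R^{\partial\Lambda_L}:\ \sum_{y}\tau_y^2\le L^{d-1/2}\Big\}.
\]
They may depend on the disorder. The reader may keep $\tau=0$ in mind.

\subsection{Examples}
\begin{itemize}
\item \emph{Random-phase sine-Gordon model:} $V(t)=-\lambda\cos(2\pi(t-a))$ with $\lambda>0$ and $a$ uniform. The cosine may be replaced by any non-constant continuous function of period one.
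\item \emph{Gaussian random field:} $V(t)=\lambda(\xi\cos2\pi t+\xi'\sin2\pi t)$ with $\xi,\xi'$ independent standard Gaussians. This is the disorder of the $XY$ model in~\cite{DHP}.
\item \emph{Non-periodic potentials:} sums of finitely many harmonics with incommensurate frequencies and independent uniform phases, or $\tanh$ of any non-constant continuous stationary process.
\end{itemize}

\subsection{Results}
The first theorem says that the fraction of the surface lying in a given bounded window tends to zero.

\begin{theorem}\label{thm:general}
Let $1\le d\le4$ and $\beta\in(0,\infty]$. For every $M>0$,
\[
\lim_{L\to\infty}\E\bigg[\sup_{\tau\in\T_L}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\big\langle 1_{\{|u_x|\le M\}}\big\rangle^\tau_{\Lambda_L}\bigg]=0.
\]
\end{theorem}

A measurable map $\eta\mapsto\mu^\eta$ into the probability measures on $\R^{\Z^d}$ is \emph{translation-covariant} if it commutes almost surely with the translations of $\Z^d$.

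\begin{corollary}
For $d\le4$ and $\beta<\infty$, there is no translation-covariant Gibbs state with $\E[\mu^\eta(u_0^2)]<\infty$.
\end{corollary}

Indeed, by Markov's inequality such a state induces a boundary condition in $\T_L$ with probability tending to one. Theorem~\ref{thm:general} then gives $\E[\mu^\eta(|u_0|\le M)]=0$ for all $M$.

The second theorem is quantitative. Let $\ln^*L$ be the number of times the logarithm must be applied to $L$ to obtain a number at most $1$.

\begin{theorem}\label{thm:periodic}
Let $d\in\{3,4\}$ and $\beta\in(0,\infty]$, and suppose that $V(\cdot+1)=V$ almost surely. There are $c,L_0>0$, depending on $\beta$ and on the law of $V$, such that for $L\ge L_0$,
\[
\E\bigg[\inf_{\tau\in\T_L}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\langle u_x^2\rangle^\tau_{\Lambda_L}\bigg]\ge
\begin{cases}c\ln\ln L,&d=3,\\ c\ln^*L,&d=4.\end{cases}
\]
\end{theorem}

The proofs bound the supremum and the infimum by measurable functions of $\eta$, so their measurability plays no role.

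\section{Background}\label{sec:background}

\emph{Predictions for periodic disorder:} The mean square height of~\eqref{eq:RPSG} is expected to grow like $\ln L$ in three dimensions~\cite{VF84,N90,K93,GL95} and like $\ln\ln L$ in four~\cite{CGL99}. In two dimensions a low-temperature phase with growth $(\ln L)^2$ is predicted~\cite{CO82,TD90}. Garban and Sep\'ulveda~\cite{GS} proved a logarithmic lower bound for the thermal fluctuations of the two-dimensional model at high temperature. For $d\ge3$ the averaged thermal variance is bounded (see the proof of Lemma~\ref{lem:charged}), so any roughness has to come from the disorder.

\smallskip
\emph{Other disordered surfaces:} For linear potentials, K\"ulske and Orlandi~\cite{KO06} proved delocalization in two dimensions, and Dario, Harel and Peled~\cite{DHP2} found the order of the fluctuations in every dimension. Dembin, Elboim, Hadas and Peled~\cite{DEHP} studied ground states in environments that decorrelate in the height direction. They proved delocalization for $d\le4$, with power-law bounds for $d\le3$, and localization for $d\ge5$. Integer-valued surfaces have no continuous symmetry and behave differently; see Bovier and K\"ulske~\cite{BK94,BK96} and, for long-range chains, Chalhoub, Dario, Faipeur and Le Ny~\cite{CDFL}.

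\smallskip
\emph{Origin of the tools:} The simultaneous shift of heights and disorder is known in physics as the statistical tilt symmetry~\cite{SVBO}. Contradicting a deterministic bound on the free energy by a central limit theorem is the idea of Aizenman and Wehr~\cite{AW90}. That differentiability of the free energy determines the state of a ferromagnet goes back to Lebowitz and Martin-L\"of~\cite{LM72}; a related argument excludes replica symmetry breaking in the random-field Ising model~\cite{C15}. Lemma~\ref{lem:stability} is a quantitative statement of this kind. Selecting a state by a generic perturbation is familiar from Aubry--Mather theory~\cite{M96}, and recovering heights from gradients is as in Sheffield's study of smooth phases~\cite{S05}. Lemma~\ref{lem:Larkin} is in the spirit of the Schwartz--Soffer inequality~\cite{SS85}.

\section{Strategy of the proof}\label{sec:strategy}

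For $\theta:\Z^d\to\R$, let $\eta^\theta$ be the disorder shifted vertically by $\theta$:
\[
\eta^\theta_x(t):=\eta_x(t-\theta_x).
\]
It has the law of $\eta$. We write $\eta^s$ when $\theta$ is the constant $s$. Both proofs examine how the surface reacts when $\eta$ is replaced by $\eta^s$. It must react, because it prefers the wells of the potential (Lemma~\ref{lem:pinning}).

\subsection{Outline of the proof of Theorem~\ref{thm:general}}
Suppose that a positive fraction of the surface stays bounded. We add a vanishing reward for bounded heights and a generic vanishing monotone field. This selects an infinite-volume state $\mu^\eta$ with finite heights. The point is that the convergence holds for almost every $\eta$, and not merely in distribution.

For a spin wave $\theta$ on scale $R$, the second difference of the free energy between $\eta^{-\theta}$, $\eta$ and $\eta^\theta$ is at most $CR^{d-2}$. Divided by $R^{d/2}$, it converges to a centered Gaussian. When $d\le4$ the Gaussian must be degenerate. We deduce that $\mu^{\eta^s}=\mu^\eta$, which is impossible.

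\subsection{Outline of the proof of Theorem~\ref{thm:periodic}}
We add a mass $m$ and let $w(m)$ be the mean square height. Let $z_x$ be the part of $\langle u_x\rangle$ that reacts to constant shifts of the disorder. It is of order one, and it is close to a trigonometric polynomial in the shifts whose range and degree are powers of $1/m$. A spin wave shows that, at a much smaller mass $m'$, the variable $z_x$ is almost orthogonal to all such polynomials. The surfaces at masses $m$ and $m'$ are therefore at distance of order one. By Lemma~\ref{lem:stability}, this distance is at most $\sqrt{2(w(m')-w(m))}$. Hence $w$ increases by a constant, and we iterate.

\section{Notation and preliminaries}\label{sec:prelim}

Constants $C,c>0$ may depend on $d$, $\beta$ and the law of $V$. We write $\cdot$ and $|\cdot|$ for the Euclidean product and norm. Functions on $\Lambda$ are extended by zero unless a boundary condition is indicated. We set $(\Delta u)_x:=\sum_{y\sim x}(u_y-u_x)$ and $D(u):=\sum_{x\sim y}(u_x-u_y)^2$.

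\subsection{The free energy}
For a Hamiltonian $H$ on $\R^\Lambda$ and a probability measure $\nu$, let
\[
\FE[H]:=-\frac1\beta\ln\int e^{-\beta H(u)}du,\qquad \F_H(\nu):=\nu(H)+\frac1\beta\,\nu\Big(\ln\frac{d\nu}{du}\Big).
\]
At $\beta=\infty$ these are $\min H$ and $\nu(H)$. The Gibbs variational principle states that $\FE[H]\le\F_H(\nu)$, with equality for the Gibbs measure. Thus $\FE$ is concave and
\begin{equation}\label{eq:tangent}
\FE[H+K]\le\FE[H]+\langle K\rangle_H .
\end{equation}

For the rest of this section, $\Lambda$ is a box and
\begin{equation}\label{eq:H}
H(u)=\frac12\,u\cdot Au+\sum_{x\in\Lambda}\big(\eta_x(u_x)+U(u_x)\big),\qquad A:=-\Delta+m^2\ \text{ on }\R^\Lambda .
\end{equation}
Here $m\in[0,1]$, and $U$ is a deterministic smooth function with $\|U\|\le2$ and $U',U''$ bounded. At $\beta=\infty$ we fix a measurable choice of minimizer. Let $H^\tau$ be the same Hamiltonian with boundary condition $\tau$, and put $N_\Lambda:=\sum_{x\in\Lambda}(1+\|\eta_x\|)$.

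\begin{lemma}[A priori bounds]\label{lem:apriori}
\begin{enumerate}
\item $|\FE[H]|+\langle D\rangle_H\le CN_\Lambda$.
\item If $\Lambda=\Lambda_L$ with $L$ large and $\tau\in\T_L$, then $|\FE[H^\tau]-\FE[H]|\le CL^{-1/4}N_\Lambda$.
\item $|\langle(Au)_x\rangle_H|\le C(1+\|\eta_x\|)$. If $\beta<\infty$, then for all $k\in\R$,
\[
\ln\big\langle e^{\beta k(Au)_x}\big\rangle_H\le C(1+k^2+\|\eta_x\|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\FE[H+sD]|\le CN_\Lambda$ for $|s|\le1/4$. For the upper bound, test with the uniform measure on $[-\frac12,\frac12]^\Lambda$. For the lower bound, keep only the edges of a spanning forest rooted on $\partial\Lambda$ and integrate. By~\eqref{eq:tangent} with $K=-D/4$, this gives (1).

By concavity, $s\mapsto\FE[H+sD]$ is $CN_\Lambda$-Lipschitz on $[-\frac18,\frac18]$. Expanding the boundary terms gives $|H^\tau-H|\le\varepsilon D+C\varepsilon^{-1}|\tau|^2$ for $\varepsilon\le 1/8$. Taking $\varepsilon=L^{-1/4}$ proves (2).

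For (3), note that
\[
H(u-k\delta_x)\le H(u)-k(Au)_x+C(1+k^2+\|\eta_x\|).
\]
Use minimality if $\beta=\infty$. Otherwise use the translation invariance of Lebesgue measure and Jensen's inequality.
\end{proof}

\subsection{Spin waves}
Write $\FE(\eta)$ for $\FE[H]$ as a function of the disorder. The change of variables $u\mapsto u+\theta$ gives, for $\theta\in\R^\Lambda$,
\begin{equation}\label{eq:spinwave}
\FE(\eta^\theta)=\frac12\,\theta\cdot A\theta+\FE\Big[H+A\theta\cdot u+\sum_x\big(U(u_x+\theta_x)-U(u_x)\big)\Big].
\end{equation}
By~\eqref{eq:tangent}, it follows that
\begin{equation}\label{eq:MW}
\FE(\eta^\theta)\le\FE(\eta)+\theta\cdot\langle Au+U'(u)\rangle_H+\frac12\,\theta\cdot A\theta+\frac12\|U''\|\,|\theta|^2 .
\end{equation}
This is our version of the Mermin--Wagner bound of~\cite{DHP}. It shows that $\theta\mapsto\FE(\eta^\theta)$ is semiconcave, hence locally Lipschitz and differentiable almost everywhere. Since $\eta^\theta$ has the law of $\eta$, it is almost surely differentiable at $0$, with
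\begin{equation}\label{eq:gradient}
\nabla_\theta\FE(\eta^\theta)\big|_{\theta=0}=\langle Au+U'(u)\rangle_H .
\end{equation}
At $\beta=\infty$ this holds for every minimizer. In particular, the minimizer is almost surely unique when $U=0$.

\subsection{Stability of near-minimizers}
Let $u\vee u'$ and $u\wedge u'$ be the coordinatewise maximum and minimum. Then
\begin{equation}\label{eq:submodular}
H(u\vee u')+H(u\wedge u')\le H(u)+H(u').
\end{equation}
We use the four functions theorem~\cite{AD78,KR80}: if non-negative measurable functions on $\R^\Lambda$ satisfy $f_1(u)f_2(u')\le f_3(u\vee u')f_4(u\wedge u')$ for all $u,u'$, then $\int f_1\int f_2\le\int f_3\int f_4$. A standard consequence is that the mean height for $H+h\cdot u$ is coordinatewise non-increasing in $h\in\R^\Lambda$. At $\beta=\infty$ the same monotonicity follows from~\eqref{eq:submodular} whenever the minimizers are unique.

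\begin{lemma}[Stability]\label{lem:stability}
Let $g:\R\to\R$ be non-decreasing and Lipschitz, and let $\Gamma(u):=\sum_{x\in\Lambda}g(u_x)$. Suppose that $|f(u)-f(u')|\le\sum_x|g(u_x)-g(u'_x)|$ for all $u,u'$. Then, for every $t>0$ and every $\nu$ with $\F_H(\nu)<\infty$,
\[
t\,|\nu(f)-\langle f\rangle_H|\le\big(\F_H(\nu)-\FE[H]\big)+\big(2\FE[H]-\FE[H+t\Gamma]-\FE[H-t\Gamma]\big).
\]
\end{lemma}

\begin{proof}
Since $g$ is monotone, $f(u)-f(u')\le\Gamma(u\vee u')-\Gamma(u\wedge u')$. With~\eqref{eq:submodular}, this gives
\[
(H-t\Gamma)(u\vee u')+(H+t\Gamma)(u\wedge u')\le(H-tf)(u)+(H+tf)(u').
\]
By the four functions theorem, or by taking minima if $\beta=\infty$,
\[
\FE[H-t\Gamma]+\FE[H+t\Gamma]\le\FE[H-tf]+\FE[H+tf].
\]
The right side is at most $\F_H(\nu)-t\nu(f)+\FE[H]+t\langle f\rangle_H$. Rearrange, and apply the same bound to $-f$.
\end{proof}

\subsection{The surface prefers the wells}

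\begin{lemma}\label{lem:pinning}
There is $c_1>0$ such that, for all $\Lambda$, $m$, $U$ and $x\in\Lambda$,
\[
\E\langle\eta_x(u_x)\rangle_H\le\E V(0)-c_1+2\|U\|.
\]
\end{lemma}

\begin{proof}
Let $H'$ be $H$ with the terms $\eta_x(u_x)$ and $U(u_x)$ removed. It does not depend on $\eta_x$. By~\eqref{eq:tangent},
\[
\langle\eta_x(u_x)\rangle_H\le\FE[H'+\eta_x(u_x)]-\FE[H']+2\|U\|.
\]
As a function of $u_x$, $H'$ equals $\frac\gamma2(u_x-\bar u)^2$ plus a constant, where $\gamma=2d+m^2$ and $\bar u=\gamma^{-1}\sum_{y\sim x}u_y$. Define
\[
\tilde V(y):=-\frac1\beta\ln\int e^{-\beta V(y+t)}\,n(dt)\quad(\beta<\infty),\qquad
\tilde V(y):=\min_t\Big(V(y+t)+\frac\gamma2t^2\Big)\quad(\beta=\infty),
\]
where $n$ is the centered Gaussian law of variance $1/(\beta\gamma)$. Integrate or minimize over $u_x$ first, and then use Jensen's inequality. This gives
\[
\FE[H'+\eta_x(u_x)]-\FE[H']\le\langle\tilde\eta_x(\bar u)\rangle_{H'} .
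\]
By independence and stationarity, the right side has mean $\E\tilde V(0)$.

It remains to see that $\E\tilde V(0)<\E V(0)$. For $\beta<\infty$ this is the strict form of Jensen's inequality. For $\beta=\infty$ we have $\tilde V\le V$. Equality of the means would force $\tilde V=V$, hence $|V(y+t)-V(y)|\le\gamma t^2/2$ for all $y,t$, and $V$ would be constant. The gap is continuous in $\gamma\in[2d,2d+1]$, so it is bounded below.
\end{proof}

\section{Proofs for general stationary potentials}\label{sec:general}

In this section $d\le4$ and $m=0$. Fix $M>0$ and a smooth compactly supported $b:\R\to[0,1]$ equal to $1$ on $[-M,M]$. Let $g:=\tanh$. For $|\kappa|,|h|\le1$, let $p_L(\kappa,h)$ be $\E\FE[H]/|\Lambda_L|$ for $\Lambda=\Lambda_L$ and $U=-\kappa b+hg$.

\subsection{Reduction to a derivative of the free energy}
Given $\ell\ge1$ and $y\in\Z^d$, call the translates of $\Lambda_\ell$ by $y+(2\ell+2)\Z^d$ \emph{blocks}. They are separated by corridors of width one. The \emph{block state} in $\Lambda_L$ samples each block contained in $\Lambda_L$ independently from its Gibbs measure with zero boundary condition. It gives the other sites independent heights, uniform on $[-\frac12,\frac12]$. These heights are centered, so the cross terms on the edges leaving a block have mean zero. Hence the block state $\nu$ satisfies
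\begin{equation}\label{eq:block}
\lim_{L\to\infty}\frac{\E\F_H(\nu)}{|\Lambda_L|}\le p_\ell(\kappa,h)+\frac C\ell ,
\end{equation}
and the limit does not depend on $y$. It follows that $\limsup p_L\le\liminf p_\ell$, so that $p:=\lim p_L$ exists. It is concave. Set
\[
\varphi(t):=\lim_{\kappa\downarrow0}\frac{p(\kappa,\kappa t)-p(0,0)}\kappa=\sup_{\kappa>0}\frac{p(\kappa,\kappa t)-p(0,0)}\kappa .
\]
The function $\varphi$ is concave and $1$-Lipschitz, and $\varphi(0)\le0$.

\begin{proposition}\label{prop:derivative}
$\varphi(0)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $H$ be~\eqref{eq:H} in $\Lambda_L$ with $U=0$. By~\eqref{eq:tangent} and Lemma~\ref{lem:apriori}(2), for all $\tau\in\T_L$ and $\kappa\in(0,1]$,
\[
\kappa\sum_x\langle b(u_x)\rangle^\tau_{\Lambda_L}\le\FE[H]-\FE\Big[H-\kappa\sum_xb(u_x)\Big]+CL^{-1/4}N_{\Lambda_L}.
\]
The upper limit of the quantity in the theorem is thus at most $(p(0,0)-p(\kappa,0))/\kappa$. This tends to $-\varphi(0)=0$ as $\kappa\downarrow0$.
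\end{proof}

We prove Proposition~\ref{prop:derivative} by contradiction. Assume from now on that $\varphi(0)<0$. Fix a point $t$ of differentiability of $\varphi$ with $|t|<|\varphi(0)|/2$, and let $\Phi:=-b+tg$.

\subsection{Construction of a localized state}
The \emph{annealed law} of a random measure $\mu^\eta$ is $\E[\mu^\eta(\cdot)]$.

\begin{lemma}\label{lem:state}
There are boxes $B_n$, eventually containing each finite set, and numbers $\kappa_n\downarrow0$ with the following property. The Gibbs measures $\mu_n^\eta$ of~\eqref{eq:H} with $\Lambda=B_n$ and $U=\kappa_n\Phi$ converge weakly, for almost every $\eta$, to a translation-covariant probability measure $\mu^\eta$ on $\R^{\Z^d}$. Under the annealed law of $\mu^\eta$, the gradients of $u$ are square-integrable, and $|\Lambda_R|^{-1}\sum_{x\in\Lambda_R}g(u_x)$ converges in probability to a constant $\bar g$.
\end{lemma}

\begin{proof}
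\emph{Step 1: the block states form a Cauchy sequence.} Write $P(\kappa):=p(\kappa,\kappa t)$, and let $H_\kappa$ be the Hamiltonian in $\Lambda_L$ with $U=\kappa\Phi$. Take $\kappa_n\downarrow0$. Let $\nu_{n,y}$ be the block state for $U=\kappa_n\Phi$, with offset $y$ and with a block size $\ell_n\to\infty$ chosen below. We can write
\[
\lim_{L\to\infty}\frac{\E\F_{H_\kappa}(\nu_{n,y})}{|\Lambda_L|}=\alpha_n+\kappa\Phi_n ,
\]
where $\Phi_n$ is the average of $\E\nu_{n,y}(\Phi(u_x))$ over a period, and $\alpha_n\ge P(0)$. By~\eqref{eq:block}, we may choose $\ell_n$ so that $\alpha_n+\kappa_n\Phi_n\le P(\kappa_n)+\kappa_n^2$. Then
\begin{equation}\label{eq:alphan}
\alpha_n\to P(0)\qquad\text{and}\qquad\Phi_n\le\varphi(t)+\kappa_n .
\end{equation}

Let $\dist_L(\nu,\nu')$ be $|\Lambda_L|^{-1}\sup_f|\nu(f)-\nu'(f)|$, the supremum being over the functions $f$ of Lemma~\ref{lem:stability}. Apply that lemma to $H_\kappa$, with $\kappa\varepsilon$ in the role of the parameter $t$ there. Using~\eqref{eq:alphan}, we get
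\begin{multline*}
\limsup_{n\to\infty}\,\sup_y\,\limsup_{L\to\infty}\E\dist_L\big(\nu_{n,y},\langle\cdot\rangle_{H_\kappa}\big)\\
\le\frac{P(0)+\kappa\varphi(t)+P(\kappa)-p(\kappa,\kappa(t+\varepsilon))-p(\kappa,\kappa(t-\varepsilon))}{\kappa\varepsilon}.
\end{multline*}
As $\kappa\downarrow0$, the right side tends to $(2\varphi(t)-\varphi(t+\varepsilon)-\varphi(t-\varepsilon))/\varepsilon$. By the choice of $t$, this tends to $0$ with $\varepsilon$. The triangle inequality gives
\[
\delta_n:=\sup_{n'>n}\,\sup_{y,y'}\,\limsup_{L\to\infty}\E\dist_L(\nu_{n,y},\nu_{n',y'})\longrightarrow0 .
\]

\emph{Step 2: the limit.} From now on $\nu_{n,y}$ denotes the block state on all of $\Z^d$. The offsets $y_n$ are independent of each other and of $\eta$, and each is uniform modulo its period. Let $\psi$ be a function of finitely many heights with
\[
|\psi(u)-\psi(u')|\le\sum_xk_x|g(u_x)-g(u'_x)|,\qquad\sum_xk_x\le1 .
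\]
Any sum of distinct translates of $\psi$ with coefficients $\pm1$ is an admissible $f$, and the signs may depend on the disorder and the offsets. Choose them to match the signs of the differences between the two states, and use translation invariance. For $n'>n$ this yields
\begin{equation}\label{eq:Cauchy}
\E\big|\nu_{n,y_n}(\psi)-\nu_{n',y_{n'}}(\psi)\big|\le\delta_n .
\end{equation}
Multiples of such $\psi$ are dense among the continuous functions on the compact space $[-\infty,\infty]^{\Z^d}$. Hence $\nu_{n,y_n}$ converges in probability to a random measure on this space. By Jensen's inequality,~\eqref{eq:Cauchy} persists when the second term is averaged over $y_{n'}$. So the limit is also that of the offset-averaged states. It is therefore a translation-covariant function $\mu^\eta$ of $\eta$ alone.

Pass to a subsequence along which the convergence is almost sure and the block containing the origin eventually contains each finite set. Fixing a typical realization of $(y_n)$ defines the boxes $B_n$.

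\emph{Step 3: the heights are finite.} Let $\chi$ be $b$ or $g$, and let $\bar\chi:=\E\mu^\eta(\chi(u_0))$. Apply~\eqref{eq:Cauchy} to a multiple, independent of $R$, of
\[
\psi_R(u):=\Big||\Lambda_R|^{-1}\sum_{x\in\Lambda_R}\chi(u_x)-\bar\chi\Big| .
\]
The blocks are independent and identically distributed under the annealed law. By the law of large numbers, $\limsup_R\E\mu^\eta(\psi_R)\le C_\chi\delta_n$ for each $n$. Thus the spatial averages of $b$ and $g$ converge in probability to $\bar b$ and $\bar g$.

By~\eqref{eq:alphan}, $-\bar b+t\bar g\le\varphi(t)$, so $\bar b\ge|\varphi(0)|-2|t|>0$. Hence some height is finite almost surely. By Lemma~\ref{lem:apriori}(1), the annealed second moments of the gradients under the offset-averaged states are bounded uniformly in $n$. By lower semicontinuity, a neighbor of a finite height is almost surely finite, and the moment bound passes to the limit. So all heights are finite.
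\end{proof}

\subsection{Invariance of the free energy under constant shifts}
Let $\FE_n(\eta)$ be the free energy of $\mu_n^\eta$, and set $\rho_x(\eta):=-\mu^\eta((\Delta u)_x)$. By Lemma~\ref{lem:apriori}(3), the gradients~\eqref{eq:gradient} of $\FE_n$ converge to $\rho$, coordinatewise in $L^2(\P)$. Hence, for finitely supported $\theta$, we have the $L^2(\P)$ limit
\begin{equation}\label{eq:G}
G_\theta(\eta):=\lim_{n\to\infty}\big(\FE_n(\eta^\theta)-\FE_n(\eta)\big)=\int_0^1\theta\cdot\rho(\eta^{r\theta})\,dr .
\end{equation}
This family is translation-covariant. By~\eqref{eq:MW}, almost surely,
\begin{equation}\label{eq:MWlimit}
G_\theta+G_{-\theta}\le D(\theta).
\end{equation}

\begin{lemma}\label{lem:neutral}
For each $s\in\R$ and each finitely supported $\theta$, $G_\theta(\eta^s)=G_\theta(\eta)$ almost surely.
\end{lemma}

\begin{proof}
We use the Hoeffding decomposition $L^2(\P)=\bigoplus_S\mathcal H_S$ over finite sets $S\subset\Z^d$. Here $\mathcal H_S$ consists of the functions of $(\eta_x)_{x\in S}$ that have mean zero in each variable. The operators $\mathcal U_\theta X(\eta):=X(\eta^\theta)$ are unitary and strongly continuous, and they preserve each $\mathcal H_S$.

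Let $F_{n,S}$ be the components of $\FE_n$. Replacing $\eta_0$ by zero changes $\FE_n$ by at most $\|\eta_0\|$, so $\sum_{S\ni0}\|F_{n,S}\|_2^2\le\E\|V\|^2$. Along a subsequence, each $F_{n,S}$ with $S\ne\emptyset$ converges weakly to some $F_S$. Subtract from $F_S$ its projection on the functions fixed by all $\mathcal U_\theta$. This does not increase its norm, and
\begin{equation}\label{eq:Hoeffding}
G_\theta=\sum_{S\ne\emptyset}(\mathcal U_\theta-1)F_S,\qquad\sum_{[S]}|S|\,\|F_S\|_2^2=\sum_{S\ni0}\|F_S\|_2^2<\infty .
\end{equation}
Here $[S]$ runs over the classes of sets modulo translation. We used that the $F_S$ are now determined by the $G_\theta$, and hence are translation-covariant.

Let $\chi:\R^d\to[0,1]$ be smooth and compactly supported, with $\chi(0)=1$. For $\theta_x=\chi(x/R)$, put
\[
X_R:=R^{-d/2}(G_\theta+G_{-\theta})=R^{-d/2}\sum_{S\ne\emptyset}(\mathcal U_\theta+\mathcal U_{-\theta}-2)F_S .
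\]
The terms are orthogonal. Only sets meeting the support of $\theta$ contribute, and each class contains at most $C|S|R^d$ of them. So we may keep finitely many classes, and replace each $F_S$ by a bounded element of $\mathcal H_S$, with an $L^2$ error that is arbitrarily small uniformly in $R$. What remains is a normalized sum of bounded, centered variables with a finite range of dependence. The central limit theorem for such sums~\cite{BR89} shows that $X_R$ converges in law to a centered Gaussian. Its variance is the limit of a Riemann sum:
\[
\sigma^2=\sum_{[S]}\int_{\R^d}\big\|(\mathcal U_{\chi(\xi)}+\mathcal U_{-\chi(\xi)}-2)F_S\big\|_2^2\,d\xi ,
\]
where a number in the subscript denotes a constant shift.

By~\eqref{eq:MWlimit}, $X_R\le CR^{d/2-2}\le C$, since $d\le4$. Therefore $\sigma=0$. By continuity, $(2-\mathcal U_s-\mathcal U_{-s})F_S=0$ for all $s\in[0,1]$. Taking the inner product with $F_S$ gives $\|\mathcal U_sF_S-F_S\|_2^2=0$. So each $F_S$ is fixed by all constant shifts, and the lemma follows from~\eqref{eq:Hoeffding}.
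\end{proof}

\subsection{Proof of Proposition~\ref{prop:derivative}}
Fix $s\in\R$. We first show that $\Delta u$ has the same law under $\mu^{\eta^s}$ and $\mu^\eta$, almost surely. If $\beta<\infty$, then~\eqref{eq:spinwave} and the uniform integrability given by Lemma~\ref{lem:apriori}(3) yield
\[
\mu^\eta\big(e^{\beta\theta\cdot\Delta u}\big)=e^{-\beta(G_\theta(\eta)-D(\theta)/2)} .
\]
So Lemma~\ref{lem:neutral}, applied to rational $\theta$, identifies the Laplace transforms. If $\beta=\infty$, then $\mu^\eta$ is a point mass with $-\Delta u=\rho(\eta)$. By~\eqref{eq:G}, $\rho_x$ is the $L^2$ limit of $G_{r\delta_x}/r$ as $r\to0$, and Lemma~\ref{lem:neutral} applies again.

Next we show that, under the annealed law, $u$ is a measurable function of $\Delta u$. This law is stationary. So translations act unitarily on its $L^2$ space, and $\Delta$ acts as a non-positive self-adjoint operator whose kernel consists of the invariant variables. Let $\zeta:=u_{e_i}-u_0\in L^2$, with $e_i$ a coordinate vector. Its ergodic averages $(u_{ne_i}-u_0)/n$ tend to zero in probability, so $\zeta$ is orthogonal to this kernel. By the spectral theorem,
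\[
\zeta=\lim_{\varepsilon\downarrow0}(\Delta-\varepsilon)^{-1}\Delta\zeta,\qquad\text{where }\Delta\zeta=(\Delta u)_{e_i}-(\Delta u)_0 .
\]
Thus $\Delta u$ determines all the differences $u_x-u_0$. By the ergodic theorem, the spatial average of $g(u_x+r)$ converges for all $r$ to a strictly increasing function of $r$. It equals $\bar g$ at $r=0$. So $u_0$ is the unique number $r$ for which $g(r+u_x-u_0)$ has spatial average $\bar g$.

We conclude that $\mu^{\eta^s}=\mu^\eta$ almost surely. Consequently,
\[
\E\mu^\eta\big(\eta_0(u_0)\big)=\E\mu^{\eta^s}\big(\eta^s_0(u_0+s)\big)=\E\mu^\eta\big(\eta_0(u_0+s)\big).
\]
Average over $s\in[0,T]$ and let $T\to\infty$. Since $\eta_0$ is a bounded function, $T^{-1}\int_0^T\eta_0(u_0+s)\,ds$ converges to the Birkhoff average of $\eta_0$, whatever the value of $u_0$. By dominated convergence, $\E\mu^\eta(\eta_0(u_0))=\E V(0)$. But Lemma~\ref{lem:pinning}, applied to $\mu_n^\eta$, gives $\E\mu^\eta(\eta_0(u_0))\le\E V(0)-c_1$ in the limit. This contradiction proves the proposition.\qed

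\section{Proofs for periodic potentials}\label{sec:periodic}

In this section $d\in\{3,4\}$, $V$ has period one, $\Lambda=\Lambda_L$ and $U=0$. We write $H_m$ for~\eqref{eq:H} and $\langle\cdot\rangle_m$ for its thermal expectation, and we set
\[
v^m_x(\eta):=\langle u_x\rangle_m,\qquad z^m_x(\eta):=v^m_x(\eta)-\int_0^1v^m_x(\eta^s)\,ds,\qquad w(m):=\frac1{|\Lambda|}\sum_{x\in\Lambda}\E\langle u_x^2\rangle_m .
\]
The superscript $m$ is dropped when it is fixed. The matrix $A^{-1}$ is dominated by the massive Green function of $\Z^d$. Hence
\begin{equation}\label{eq:Green}
0\le A^{-1}(x,y)\le C,\qquad\sum_yA^{-1}(x,y)\le m^{-2},\qquad\sum_yA^{-1}(x,y)|y-x|^2\le Cm^{-4}.
\end{equation}

\subsection{The response to shifts of the disorder}
By the change of variables behind~\eqref{eq:spinwave}, the mean height for $H_m+A\theta\cdot u$ is $v(\eta^\theta)-\theta$. It is therefore non-increasing in $A\theta$. This has two consequences.

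First, $A1\ge0$ and $\eta^1=\eta$, so $s-1\le v_x(\eta^s)-v_x(\eta)\le s$ for $s\in[0,1]$. Thus
\begin{equation}\label{eq:zbounded}
|z_x|\le1/2 .
\end{equation}
Second, let $\theta^\pm:=A^{-1}(A\theta)_\pm$. Both $v(\eta)$ and $v(\eta^\theta)-\theta$ lie between $v(\eta^{\theta^+})-\theta^+$ and $v(\eta^{-\theta^-})+\theta^-$. The gap between these bounds has mean $\theta^++\theta^-$, and $|\theta_x|\le\theta^+_x+\theta^-_x$. So
\begin{equation}\label{eq:response}
\E|v_x(\eta^\theta)-v_x(\eta)|\le2\sum_yA^{-1}(x,y)\,|(A\theta)_y| .
\end{equation}

\begin{lemma}\label{lem:charged}
There is $c_2>0$ such that $\E z_x^2\ge c_2$ for all $L$, all $m\in[0,1]$ and all $x\in\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $\E z_x^2\to0$ along a sequence of triples $(L,m,x)$. Let $s$ be uniform on $[0,1]$ and independent of $\eta$. Let $\pi$ and $\pi'$ be the thermal laws of $u_x$ for the disorders $\eta$ and $\eta^s$. We claim that their Prokhorov distance tends to zero in probability.

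For $\beta=\infty$ they are point masses at distance $|z_x(\eta^s)-z_x(\eta)|$, and the claim is clear. For $\beta<\infty$, let $K(t,\eta):=\ln\langle e^{tu_x}\rangle$. Its derivative in $t$ is $v_x(\eta^\theta)-\theta_x$, with $\theta=-\beta^{-1}tA^{-1}\delta_x$. Integrating, we find
\[
\E|K(t,\eta^s)-K(t,\eta)|\le2|t|\,\E|z_x|,\qquad\E\big[K(t,\eta)-tv_x(\eta)\big]=\frac{t^2A^{-1}(x,x)}{2\beta}\le Ct^2 .
\]
The last integrand is non-negative. Center both $\pi$ and $\pi'$ at $v_x(\eta)$. By these bounds and~\eqref{eq:zbounded}, their Laplace transforms at $\pm2$ are bounded in probability, and their log-Laplace transforms have $L^1([-1,1])$ distance tending to zero in probability. The laws whose Laplace transforms at $\pm2$ are at most a given constant form a compact set. On this set the log-Laplace transform on $[-1,1]$ is continuous and injective. The claim follows.

The function $\eta_x$ is uniformly continuous, has the fixed law of $V$, and has an integrable supremum. Hence $\E|\pi'(\eta_x)-\pi(\eta_x)|\to0$. On the other hand,
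\[
\E\pi'(\eta_x)=\E\langle\eta_x(u_x+s)\rangle=\E\int_0^1V(r)\,dr=\E V(0).
\]
This contradicts Lemma~\ref{lem:pinning}.
\end{proof}

\subsection{Fourier decomposition}
The torus $(\R/\Z)^\Lambda$ acts on the disorder by $\eta\mapsto\eta^\theta$, preserving $\P$. Every $X\in L^2(\P)$ is thus the orthogonal sum of the components
\[
X^{(q)}(\eta):=\int_{[0,1]^\Lambda}X(\eta^\theta)e^{-2\pi iq\cdot\theta}\,d\theta,\qquad q\in\Z^\Lambda,
\]
and $X^{(q)}(\eta^\theta)=e^{2\pi iq\cdot\theta}X^{(q)}(\eta)$. Call $q$ \emph{charged} if $\sum_yq_y\ne0$. The variable $z_x$ is the sum of the charged components of $v_x$. By~\eqref{eq:gradient},
\begin{equation}\label{eq:Fourier}
z_x^{(q)}=2\pi i\,(A^{-1}q)_x\,\FE^{(q)}\qquad\text{for charged }q .
\end{equation}
Let $\Q_{x,\ell}$ be the set of $q$ supported in $x+\Lambda_\ell$ with $\max_y|q_y|\le\ell$. Let $\Pi_{x,\ell}$ be the orthogonal projection on the corresponding components.

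\begin{lemma}\label{lem:local}
If $m\in(0,1]$ and $\ell=\lceil m^{-3}\rceil$, then $\|(1-\Pi_{x,\ell})z^m_x\|_2^2\le Cm$ for all $x\in\Lambda$.
\end{lemma}

\begin{proof}
Take independent shifts $\theta_y$, uniform on $[0,1/\ell]$ for $y\in x+\Lambda_\ell$ and uniform on $[0,1]$ otherwise. Then $|(A\theta)_y|\le C/\ell+C1_{\{|y-x|\ge\ell\}}$. By~\eqref{eq:zbounded},~\eqref{eq:response} and~\eqref{eq:Green},
\[
\E|z_x(\eta^\theta)-z_x(\eta)|^2\le2\,\E|v_x(\eta^\theta)-v_x(\eta)|\le\frac C{\ell m^2}+\frac C{\ell^2m^4}\le Cm .
\]
The left side equals $\sum_q\|z_x^{(q)}\|_2^2\,\E|e^{2\pi iq\cdot\theta}-1|^2$. For $q\notin\Q_{x,\ell}$ we have $|\E e^{2\pi iq\cdot\theta}|\le1/\pi$, so the last expectation is at least $1$.
\end{proof}

The next lemma is where the spin wave, and the restriction on the dimension, enter. Set $b_3(R):=R$ and $b_4(R):=\ln R$.

\begin{lemma}\label{lem:Larkin}
If $4\ell^2\le R\le L/4$ and $m\le1/R$, then
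\[
\sum_{x\in\Lambda_{\lfloor L/2\rfloor}}\|\Pi_{x,\ell}z^m_x\|_2^2\le\frac{C\ell^{3d+2}}{b_d(R)}\,|\Lambda| .
\]
\end{lemma}

\begin{proof}
Fix $x\in\Lambda_{\lfloor L/2\rfloor}$ and a smooth $\chi$ equal to $1$ on $[-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Define
\[
\theta_y:=\chi\Big(\frac{|y-x|}R\Big)\quad(d=3),\qquad\theta_y:=\chi\Big(\frac{\ln|y-x|}{\ln R}\Big)\quad(d=4).
\]
This function is supported in $\Lambda$ and equals $1$ on $x+\Lambda_\ell$.

We claim that $|A\theta|^2\le C/b_d(R)$. For $d=3$, $A\theta$ is $O(R^{-2})$ on $O(R^3)$ sites. For $d=4$, we have $|(\Delta\theta)_y|\le C(1+|y-x|)^{-2}/\ln R$ on the ball of radius $R+1$, so $|\Delta\theta|^2\le C/\ln R$. Moreover $|\theta_y|\le C\ln(R/|y-x|)/\ln R$ for $0<|y-x|\le R$, so $m^4|\theta|^2\le C/(\ln R)^2$.

If $q\in\Q_{x,\ell}$ is charged, then $q\cdot\theta$ is a non-zero integer. Therefore
\[
1\le|q\cdot\theta|\le|A^{-1}q|\,|A\theta|,\qquad\text{and so}\qquad|A^{-1}q|^2\ge c\,b_d(R).
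\]
On the other hand, $|(A^{-1}q)_x|\le C\ell^{d+1}$ by~\eqref{eq:Green}. With~\eqref{eq:Fourier}, we get
\[
\|z_x^{(q)}\|_2^2\le\frac{C\ell^{2d+2}}{b_d(R)}\sum_{y\in\Lambda}\|z_y^{(q)}\|_2^2 .
\]
Sum over $x$ and over $q\in\Q_{x,\ell}$. Each non-zero $q$ belongs to at most $C\ell^d$ of the sets $\Q_{x,\ell}$, and $\sum_y\sum_q\|z_y^{(q)}\|_2^2\le|\Lambda|$ by~\eqref{eq:zbounded}.
\end{proof}

\subsection{Comparison of two masses}

\begin{lemma}\label{lem:masses}
If $0\le m'<m\le1$, then $w(m')\ge w(m)$ and
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\E|v^{m'}_x-v^m_x|\le\sqrt{2(w(m')-w(m))}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the Gibbs measure of $H_{m'}$, and let $\gamma:=(m^2-m'^2)/2$. Then $\F_{H_m}(\nu)=\FE[H_{m'}]+\gamma\langle|u|^2\rangle_{m'}$. Also, $\FE[H_{m'}]\le\FE[H_m]-\gamma\langle|u|^2\rangle_m$ by~\eqref{eq:tangent}. Hence
\[
0\le\E\big[\F_{H_m}(\nu)-\FE[H_m]\big]\le\gamma\,|\Lambda|\,(w(m')-w(m)).
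\]
Let $\Gamma(u):=\sum_xu_x$. Taking expectations in~\eqref{eq:spinwave} with $A\theta=\pm t1$ gives
\[
\E\big[2\FE[H_m]-\FE[H_m+t\Gamma]-\FE[H_m-t\Gamma]\big]=t^2\,1\cdot A^{-1}1\le\frac{t^2|\Lambda|}{m^2}.
\]
Apply Lemma~\ref{lem:stability} with $g(r)=r$ and $f(u)=\sum_x\operatorname{sign}(v_x^{m'}-v_x^m)u_x$. The average in the statement is then at most $m^2(w(m')-w(m))/(2t)+t/m^2$. Optimize over $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:periodic}}
Let $r$ be large, and put $R:=r^{34}$ if $d=3$ and $R:=\exp(r^{43})$ if $d=4$. Assume that $R\le L/4$. Set $m:=1/r$, $m':=1/R$ and $\ell:=\lceil r^3\rceil$, so that $\ell^{3d+2}/b_d(R)\le C/r$. By Lemma~\ref{lem:charged} and the triangle inequality,
\[
c_2\le\|z_x^m\|_2^2\le3\|(1-\Pi_{x,\ell})z_x^m\|_2^2+3\|z_x^m-z_x^{m'}\|_2^2+3\|\Pi_{x,\ell}z_x^{m'}\|_2^2 .
\]
By~\eqref{eq:zbounded}, $\|z_x^m-z_x^{m'}\|_2^2\le2\,\E|v_x^m-v_x^{m'}|$. Average over $x\in\Lambda_{\lfloor L/2\rfloor}$ and use Lemmas~\ref{lem:local},~\ref{lem:Larkin} and~\ref{lem:masses}. We obtain
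\[
c_2\le\frac Cr+C\sqrt{w(1/R)-w(1/r)} .
\]
So there are $r_0,c>0$, independent of $L$, such that $w(1/R)\ge w(1/r)+c$ whenever $r\ge r_0$ and $R\le L/4$.

Iterate the map $r\mapsto R$, starting from $r_0$. For large $L$, the number of steps before exceeding $L^{1/8}$ is at least $c\ln\ln L$ if $d=3$, and at least $c\ln^*L$ if $d=4$. Since $w$ is non-increasing, $w(L^{-1/8})$ is bounded below by a constant times the same quantities.

It remains to remove the mass. Let $m=L^{-1/8}$ and $\tau\in\T_L$. By~\eqref{eq:tangent},
\[
\FE[H^\tau_m]-\FE[H^\tau_0]\le\frac{m^2}2\langle|u|^2\rangle^\tau_\Lambda,\qquad\FE[H_m]-\FE[H_0]\ge\frac{m^2}2\langle|u|^2\rangle_m .
\]
By Lemma~\ref{lem:apriori}(2), the left sides differ by at most $CL^{-1/4}N_\Lambda=Cm^2N_\Lambda$. Therefore
\[
\inf_{\tau\in\T_L}\langle|u|^2\rangle^\tau_\Lambda\ge\langle|u|^2\rangle_m-CN_\Lambda .
\]
Dividing by $|\Lambda|$ and taking expectations gives the lower bound $w(L^{-1/8})-C$. This proves the theorem.\qed

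\section{Discussion and open problems}\label{sec:discussion}

\textbf{The rate of growth:} Theorem~\ref{thm:periodic} does not reach the predicted orders $\ln L$ and $\ln\ln L$. Our argument gains a constant only when the length scale passes from $r$ to a power of $r$ in three dimensions, or to the exponential of such a power in four. The loss comes from Lemma~\ref{lem:local}. It rests on~\eqref{eq:response}, which ignores cancellations between the shifts at different sites.

\medskip
\textbf{A single height:} Both theorems concern averages over the box. We expect the same conclusions for the height at the origin, but we have not proved them.

\medskip
\textbf{Vector displacements:} The displacement of a three-dimensional vortex lattice has two components. Lemma~\ref{lem:neutral} needs no ordering, but Lemma~\ref{lem:stability} does. It would be very interesting to prove roughness for periodic potentials with $u_x\in\R^n$ and $n\ge2$.

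\medskip
\textbf{Two dimensions:} Theorem~\ref{thm:general} covers $d=2$, including zero temperature. It does not address the predicted growth $(\ln L)^2$ of~\eqref{eq:RPSG} at low temperature.

\end{document}
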